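\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm, enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\newcommand{\from}{\colon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\outd}{out}
\DeclareMathOperator{\ind}{in}

\begin{document}
\title[Measurable colorings]{Measurable colorings of acyclic expanding graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The measurable chromatic number of the Bernoulli shift of the free group on two generators was known to be either three or four. We show that it is three, and that for three generators it is four. More generally, for $k \geq 3$, every acyclic, expanding, probability measure preserving Borel graph with degrees at most $2k-2$ has a Borel proper $k$-coloring almost everywhere. In particular, the $4$-regular tree has a proper $3$-coloring that is a factor of iid.
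\end{abstract}

\section{Introduction}

Let $G$ be a Borel graph of bounded degree on a standard probability space $(X,\mu)$, and write $G_x$ for the set of neighbors of $x$. A \emph{proper $k$-coloring} of $G$ is a function $c \from X \to \{1,\dots,k\}$ that takes different values at adjacent vertices. The \emph{measurable chromatic number} of $G$ is the least $k$ for which the restriction of $G$ to some conull $G$-invariant Borel set has a Borel proper $k$-coloring. Although an acyclic graph can always be colored with two colors, its measurable chromatic number may be arbitrarily large.

The basic example comes from the free group $\F_n = \langle s_1,\dots,s_n\rangle$, $n \geq 2$, acting by shifts on $Y^{\F_n}$ with the product measure. Here $Y$ is any standard probability space that is not a point mass. The \emph{shift graph} joins each $x$ to the points $s_i^{\pm1}x$, and outside a null set it is acyclic and $2n$-regular. We denote its measurable chromatic number by $\chi_\mu(\F_n)$.

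With no null set discarded, Borel colorings of the free part of the shift require $2n+1$ colors, by a theorem of Marks \cite{marks}. The measurable Brooks theorem of Conley, Marks and Tucker-Drob \cite{cmt} gives $\chi_\mu(\F_n) \leq 2n$. For large $n$ the order of magnitude is $n/\log n$; the lower bound was observed by Lyons and Nazarov \cite{ln}, and the upper bound is due to Bernshteyn \cite{bernshteyn}. These results leave open the first case: is $\chi_\mu(\F_2)$ equal to $3$ or to $4$? (See the survey \cite{km} and the discussion in \cite{thornton}.) Shi and Wormald \cite{sw} proved that random $4$-regular graphs are $3$-colorable with high probability. The closest earlier work is that of Thornton \cite{thornton}, who showed that the $4$-regular tree has factor of iid $4$-colorings in which the fourth color has arbitrarily small density, and who also constructed $5$-colorings of the $6$-regular tree.

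We answer the question by means of a general coloring theorem. The graph $G$ is \emph{$\mu$-preserving} if every Borel partial injection whose graph is contained in $G$ preserves $\mu$. We regard $G$ as a symmetric set of ordered pairs, and for Borel $D \subseteq G$ we put $M(D) = \int_X |D_x|\,d\mu$, where $D_x = \{y : (x,y) \in D\}$. For $Z \subseteq X$ let $\partial Z = \{(x,y) \in G : x \in Z,\ y \notin Z\}$. We call $G$ \emph{expanding} if there is $h>0$ such that
\[
  M(\partial Z) \geq h\,\mu(Z)\,(1-\mu(Z))
\]
for every Borel set $Z$. This holds, for instance, for the graph of any action with a spectral gap.

\begin{theorem}\label{thm:expanding}
  Let $k \geq 3$, and let $G$ be an acyclic, expanding, $\mu$-preserving Borel graph with all degrees at most $2k-2$. Then the measurable chromatic number of $G$ is at most $k$.
\end{theorem}

A random coloring of the $d$-regular tree $T_d$ is a \emph{factor of iid} if it is a measurable $\Aut(T_d)$-equivariant function of independent uniform labels on the vertices. Theorem~\ref{thm:expanding} applies both to such colorings and to shift graphs.

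\begin{theorem}\label{thm:free}
  We have $\chi_\mu(\F_2) = 3$ and $\chi_\mu(\F_3) = 4$, and in general $\chi_\mu(\F_n) \leq n+1$. Moreover, for every $d \geq 3$ the tree $T_d$ has a factor of iid proper coloring with $\lceil d/2 \rceil + 1$ colors.
\end{theorem}

Only the upper bounds here are new. Expansion can be dispensed with if we lower the degree bound by one, or if we allow a small error.

\begin{theorem}\label{thm:general}
  Let $k \geq 3$, and let $G$ be an acyclic $\mu$-preserving Borel graph.
  \begin{enumerate}[\upshape(a)]
    \item If all degrees are at most $2k-3$, then the measurable chromatic number of $G$ is at most $k$.
    \item If all degrees are at most $2k-2$, then for every $\epsilon>0$ there is a Borel set $A$ with $\mu(A) \geq 1-\epsilon$ such that $G \restriction A$ has a Borel proper $k$-coloring.
  \end{enumerate}
\end{theorem}

Part (a) is a measurable counterpart of Kostochka's bound $d/2+2$ for the chromatic number of finite graphs of maximum degree $d$ and large girth \cite{kostochka}. Part (b) extends Thornton's approximate $3$-colorability from the shift to all free measure preserving actions of $\F_2$.

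The proofs rest on the potential function argument that Conley and Tamuz \cite{ct} used to find unfriendly colorings. One makes local improvements along a sequence of Borel independent sets, bounds the measure of the changed vertices by the drop in a potential, and concludes with the Borel--Cantelli lemma. Our potential is the measure of the set of uncolored vertices. We apply the argument to improvements of growing size, as was done for matchings by Elek and Lippner \cite{el} and Lyons and Nazarov \cite{ln}, and for edge colorings by Greb\'ik and Pikhurko \cite{gp}. To control the large improvements we use the ``whitening'' procedure from the study of random colorings \cite{parisi, molloy}, which identifies the vertices whose color is hard to change. The main new step is a counting inequality, valid up to degree exactly $2k-2$, which says that the rate of whitening is bounded below by the boundary of the region that is still frozen.

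We do not know whether expansion is needed in Theorem~\ref{thm:expanding}. In particular, does every free measure preserving action of $\F_2$ have a measurable proper $3$-coloring? Our method also does not decide the finite analogue, going back to Gr\"unbaum \cite{grunbaum}, of whether all $4$-regular graphs of large girth are $3$-colorable.

\section{Proofs}

We use two standard tools. The first is the mass transport principle: if $G$ is $\mu$-preserving and $\varphi \geq 0$ is a Borel function on pairs of vertices lying in a common component, then $\int \sum_y \varphi(x,y)\,d\mu(x) = \int \sum_y \varphi(y,x)\,d\mu(x)$. The second is that every Borel graph of bounded degree has a Borel proper coloring with finitely many colors, and hence a Borel maximal independent set \cite[\S4]{kst}. The $G$-saturation of a null set is null, and we will discard countably many such saturations.

\begin{proof}[Proof of Theorem~\ref{thm:expanding}]
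  Put $\Delta = 2k-2$. A \emph{partial coloring} is a function $c \from X \to \{0,1,\dots,k\}$ such that no two adjacent vertices have the same nonzero value. The \emph{colors} are $1,\dots,k$, and $U(c) = c^{-1}(0)$ is the set of \emph{uncolored} vertices. A finite connected set $S$ is \emph{improvable} if some partial coloring agrees with $c$ outside $S$ and has fewer uncolored vertices in $S$. We call $c$ \emph{$K$-stable} if no connected set with at most $K$ vertices is improvable.

  We begin with the argument of Conley and Tamuz.

  \begin{claim}\label{cl:flip}
    Let $c$ be a Borel partial coloring and let $K \geq 1$. After discarding an invariant null set, there is a $K$-stable Borel partial coloring $c'$ with $\mu(\{c \neq c'\}) \leq K\mu(U(c))$.
  \end{claim}

  \begin{proof}[Proof of the claim]
    Consider the connected sets with at most $K$ vertices, and join two of them if they meet or are adjacent. This is a Borel graph of bounded degree. Cycling through the classes of a finite Borel coloring, we get Borel independent families $(\mathcal{S}_n)_{n \in \N}$ such that each of these sets belongs to infinitely many $\mathcal{S}_n$.

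    Let $c_0 = c$. To obtain $c_{n+1}$ from $c_n$, recolor each improvable $S \in \mathcal{S}_n$ so as to decrease its number of uncolored vertices, choosing among the finitely many options in a Borel way. The sets in $\mathcal{S}_n$ are disjoint and non-adjacent, so $c_{n+1}$ is a partial coloring. Let $B_n = \{c_n \neq c_{n+1}\}$. Each recolored set has at most $K$ vertices and loses at least one uncolored vertex, so mass transport gives
    \[
      \mu(B_n) \leq K\bigl(\mu(U(c_n)) - \mu(U(c_{n+1}))\bigr).
    \]
    Therefore $\sum_n \mu(B_n) \leq K\mu(U(c))$. By the Borel--Cantelli lemma, outside an invariant null set the sequence $c_n$ is eventually constant at every vertex. Let $c'$ be its limit, which is a partial coloring and differs from $c$ only on $\bigcup_n B_n$.

    Given a connected set $S$ with $|S| \leq K$, choose $n$ with $S \in \mathcal{S}_n$ so large that $c_n = c_{n+1} = c'$ on $S$ and its neighbors. Then $S$ was not improvable for $c_n$, and so it is not improvable for $c'$.
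  \end{proof}

  Next, given a partial coloring $c$, we define sets $D_t = D_t(c) \subseteq G$ of \emph{frozen} directed edges. Let $D_0$ be the set of $(v,w) \in G$ such that $w$ is colored. Let $D_{t+1}$ be the set of $(v,w) \in D_0$ such that for every color $\gamma \neq c(w)$ there is a neighbor $z \neq v$ of $w$ with $c(z) = \gamma$ and $(w,z) \in D_t$. By induction, $D_0 \supseteq D_1 \supseteq \cdots$.

  \begin{claim}\label{cl:paths}
    Let $L \geq 1$ and $t \geq 0$, and let $c$ be a $K$-stable Borel partial coloring with $K \geq 2L + \Delta^t$. Then $L\,\mu(U(c)) \leq M(D_t)$.
  \end{claim}

  \begin{proof}[Proof of the claim]
    We first show by induction on $t$ that an edge which is not frozen can be \emph{released}, in the following sense. If $w$ is colored and $(v,w) \in G \setminus D_t$, then there is a connected set $S$ of at most $\Delta^t$ colored vertices, with $w \in S$ and $v \notin S$, which can be recolored so that the color of $w$ changes and no edge, except possibly $vw$, has two ends of the same color.

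    For $t=0$ there is nothing to prove. For $t \geq 1$ there is a color $\gamma \neq c(w)$ such that $(w,z) \notin D_{t-1}$ for every neighbor $z \neq v$ of $w$ that has color $\gamma$. Release each of these edges $(w,z)$, and give $w$ the color $\gamma$. Since $G$ is acyclic, the sets used for different $z$ lie in different components of $G - w$, so the recolorings do not interfere. At most $1 + (\Delta-1)\Delta^{t-1} \leq \Delta^t$ vertices are involved.

    Now for each $u \in U(c)$ we construct a path $P_u = (w_0, \dots, w_L)$ with $w_0 = u$ and $w_1,\dots,w_L$ colored, such that for $j<L$ no neighbor of $w_j$ off the path has the color $c(w_{j+1})$. Given an initial segment $w_0,\dots,w_i$ of such a path, \emph{shifting to $w_i$} means giving $w_j$ the color $c(w_{j+1})$ for all $j<i$ and leaving $w_i$ uncolored. The result is a partial coloring, because a path in an acyclic graph has no chords.

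    As $u$ has at most $2k-2$ neighbors, some color occurs at most once among them. It must occur, since $\{u\}$ is not improvable, and we let $w_1$ be the neighbor with this color. Suppose that $w_i$ has been chosen, where $1 \leq i < L$. It has at most $2k-3$ neighbors other than $w_{i-1}$, so one of the $k-1$ colors $\gamma \neq c(w_i)$ occurs at most once among them. If $\gamma$ did not occur, then we could shift to $w_i$ and give $w_i$ the color $\gamma$, contradicting stability. Let $w_{i+1}$ be the neighbor in question. Always taking the least eligible color makes the construction Borel.

    The paths $P_u$ are pairwise disjoint. Indeed, suppose that $u \neq u'$, and let $w$ be the first vertex of $P_{u'}$ that lies on $P_u$. Then $w$ is colored, and the segments from $u$ and from $u'$ to $w$ together form a path with at most $2L+1$ vertices. Shift to $w$ along both segments. This colors $u$ and $u'$ and uncolors only $w$, contradicting stability.

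    Moreover, every edge $(w_{i-1},w_i)$ of $P_u$ lies in $D_t$. Otherwise we could release this edge and give $w_j$ the color $c(w_{j+1})$ for all $j<i$. Then $w_{i-1}$ has the old color of $w_i$, while $w_i$ has a different color, so we again have a partial coloring. It colors $u$, uncolors nothing, and differs from $c$ within a connected set of at most $L + \Delta^t$ vertices. This too contradicts stability.

    Thus each uncolored vertex is assigned $L$ edges of $D_t$, and no edge is assigned twice. The claim follows by mass transport.
  \end{proof}

  To bound $M(D_t)$, let $Z_t = Z_t(c)$ be the set of colored vertices $w$ such that for every color $\gamma \neq c(w)$ there is a neighbor $z$ of $w$ with $c(z) = \gamma$ and $(w,z) \in D_t$. These sets decrease with $t$. If $(v,w) \in D_{t+1}$ then $w \in Z_t$, and hence
  \begin{equation}\label{eq:heads}
    M(D_{t+1}) \leq \Delta\,\mu(Z_t).
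  \end{equation}

  \begin{claim}\label{cl:count}
    For every Borel partial coloring and every $t \geq 0$,
    \[
      M(\partial Z_t) \leq 2\bigl(M(D_t) - M(D_{t+1})\bigr).
    \]
  \end{claim}

  \begin{proof}[Proof of the claim]
    Let $\outd(w)$ be the number of $z$ with $(w,z) \in D_t$, and let $\ind(w)$ be the number of $v$ with $(v,w) \in D_{t+1}$. By mass transport, these functions have integrals $M(D_t)$ and $M(D_{t+1})$. If $w \notin Z_t$ then $\ind(w) = 0$.

    Suppose that $w \in Z_t$. Each of the $k-1$ colors other than $c(w)$ then occurs among the neighbors $z$ with $(w,z) \in D_t$. Call such a neighbor \emph{solitary} if it is the only one of them with its color, and let $r$ be the number of solitary neighbors. By the definition of $D_{t+1}$, a neighbor $v$ satisfies $(v,w) \in D_{t+1}$ if and only if it is not solitary. Therefore
    \[
      \ind(w) = |G_w| - r
      \qquad\text{and}\qquad
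      \outd(w) \geq r + 2(k-1-r) = \Delta - r.
    \]
    Integrating $\outd - \ind$, we obtain
    \begin{equation}\label{eq:count}
      M(D_t) - M(D_{t+1}) \geq \int_{Z_t} (\Delta - |G_w|)\,d\mu(w) + \int_{X \setminus Z_t} \outd(v)\,d\mu(v).
    \end{equation}
    Both terms on the right are nonnegative.

    Now let $(w,v) \in \partial Z_t$. If $v$ is not a solitary neighbor of $w$, then $(v,w) \in D_{t+1} \subseteq D_t$, so this edge is counted by $\outd(v)$. By \eqref{eq:count}, the edges of this kind have $M$-measure at most $M(D_t) - M(D_{t+1})$. If $v$ is solitary then $(w,v) \in D_t$, whereas $(w,v) \notin D_{t+1}$ because $v \notin Z_t$. So the edges of this second kind obey the same bound.
  \end{proof}

  Combined with expansion, Claim~\ref{cl:count} will make $M(D_t)$ decay exponentially, provided that $Z_t$ is not nearly all of $X$. The next claim supplies a starting point at which this is the case.

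  \begin{claim}\label{cl:start}
    There are $N \geq 1$ and $s>0$ such that for every $\epsilon>0$ some Borel partial coloring $c$ satisfies $\mu(U(c)) \leq \epsilon$ and $\mu(Z_N(c)) \leq 1-s$.
  \end{claim}

  \begin{proof}[Proof of the claim]
    By Claim~\ref{cl:flip} and the case $t=0$ of Claim~\ref{cl:paths}, there are Borel partial colorings $c^n$ with $\mu(U(c^n)) \to 0$. If $\liminf_n \mu(Z_N(c^n)) < 1$ for some $N$, then we are done. So we may assume that for every $R \geq 2$ there is a Borel partial coloring $c$ with $\mu(X \setminus Z_R(c)) \leq 1/R$. Fix $R$ and such a $c$, and note that $\mu(U(c)) \leq 1/R$.

    For each pair of colors $\{a,b\}$, let $H_{ab}$ be the subgraph induced on the vertices of color $a$ or $b$. A vertex $w \in Z_R$ of color $a$ has a neighbor $z$ of color $b$ with $(w,z) \in D_R$. Unwinding the definition of $D_R$, we can extend this edge to a path with $R+2$ vertices in $H_{ab}$. Hence the components of $H_{ab}$ with at most $R$ vertices are disjoint from $Z_R$.

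    Partition $H_{ab}$ in a Borel way into connected \emph{pieces} of bounded size, each of which either has more than $R$ vertices or is an entire component. To do so, take a maximal Borel family of disjoint connected subsets of size $R+1$. What remains has components with at most $R$ vertices, and we attach each of them to an adjacent member of the family whenever there is one. A \emph{cut} is an edge of some $H_{ab}$ that joins two different pieces of $H_{ab}$.

    We count these objects by their \emph{density}, which for a Borel family $\mathcal{S}$ of finite connected sets is $\int \sum_{x \in S \in \mathcal{S}} |S|^{-1}\,d\mu(x)$. Let $p = 1 - \mu(U(c))$. Summed over all pairs $\{a,b\}$, the vertices of the graphs $H_{ab}$ have density $(k-1)p$, and their edges have density at most $\Delta p/2 = (k-1)p$. A piece with $m$ vertices contains $m-1$ edges. By mass transport, the total density of the cuts is therefore at most the total density of the pieces, which is at most
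    \[
      (k-1)\Bigl(\mu(X \setminus Z_R) + \frac1R\Bigr) \leq \frac{\Delta}{R}.
    \]

    Choose a color $j$ whose class has measure at least $p/k \geq 1/(2k)$, and choose two other colors $a$ and $b$. Uncolor both ends of every cut of $H_{ab}$. Then toss a fair coin for each piece of $H_{ab}$, and interchange $a$ and $b$ on that piece if the coin shows heads. We use one independent coin for each class of a finite Borel coloring of the pieces, chosen so that distinct pieces containing neighbors of a common vertex are in different classes. Every outcome is a Borel partial coloring $c'$ with $\mu(U(c')) \leq (2\Delta+1)/R$.

    Let $w$ have color $j$. Since $G$ is acyclic, the neighbors of $w$ in $H_{ab}$ lie in different pieces, and so their coins are independent. With probability at least $2^{-\Delta}$ none of them ends up with color $b$, and in that case $w \notin Z_1(c')$. Hence some outcome satisfies $\mu(Z_1(c')) \leq 1 - 2^{-\Delta}/(2k)$. As $R$ was arbitrary, the claim holds with $N=1$ and $s = 2^{-\Delta}/(2k)$.
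  \end{proof}

  Fix $N$ and $s$ as in Claim~\ref{cl:start}, let $h$ witness that $G$ is expanding, and put
  \[
    \kappa = \frac{s}{2\Delta^{N+2}}, \qquad \theta = \Bigl(1 + \frac{hs}{4\Delta}\Bigr)^{-1}.
  \]
  Choose $T \geq N$ with $\sum_{t \geq T} 3\Delta^2\theta^{t-N} \leq \kappa/2$. Then use Claim~\ref{cl:start} to choose $c$ with $3\Delta^T\mu(U(c)) \leq \kappa/2$ and $\mu(Z_N(c)) \leq 1-s$.

  Consider any Borel partial coloring $c'$ with $\mu(\{c \neq c'\}) \leq \kappa$. Whether a vertex belongs to $Z_N$ depends only on the colors within distance $N+1$ of it, and a ball of that radius has at most $\Delta^{N+2}$ vertices. So $\mu(Z_t(c')) \leq \mu(Z_N(c')) \leq 1 - s/2$ for all $t \geq N$. For such $t$, Claim~\ref{cl:count}, expansion and \eqref{eq:heads} give
  \[
    M(D_t(c')) - M(D_{t+1}(c')) \geq \frac{hs}{4}\,\mu(Z_t(c')) \geq \frac{hs}{4\Delta}\,M(D_{t+1}(c')).
  \]
  It follows that
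  \begin{equation}\label{eq:decay}
    M(D_t(c')) \leq \Delta\,\theta^{t-N} \qquad \text{for all } t \geq N.
  \end{equation}

  Now define $3\Delta^t$-stable partial colorings $c_t$, for $t \geq T$, by repeated use of Claim~\ref{cl:flip}: obtain $c_T$ from $c$, and $c_{t+1}$ from $c_t$. Then $\mu(\{c \neq c_T\}) \leq \kappa/2$. Claim~\ref{cl:paths} with $L = \Delta^t$ gives $\mu(U(c_t)) \leq \Delta^{-t}M(D_t(c_t))$, and so
  \begin{equation}\label{eq:step}
    \mu(\{c_t \neq c_{t+1}\}) \leq 3\Delta^{t+1}\mu(U(c_t)) \leq 3\Delta\,M(D_t(c_t)).
  \end{equation}
  If $\mu(\{c \neq c_t\}) \leq \kappa$, then by \eqref{eq:decay} the right side is at most $3\Delta^2\theta^{t-N}$. By induction and the choice of $T$, both of these bounds hold for every $t \geq T$.

  The measures in \eqref{eq:step} are thus summable. By the Borel--Cantelli lemma, outside an invariant null set the sequence $c_t$ is eventually constant at every vertex, and its limit is a Borel partial coloring. Since $\mu(U(c_t)) \to 0$, the limit leaves only a null set uncolored. Discarding the saturation of that set, we have a proper $k$-coloring.
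\end{proof}

To apply Theorem~\ref{thm:expanding} to trees we need only a known spectral gap.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
  Suppose that $G$ is $d$-regular and $\mu$-preserving, and that the operator $Pf(x) = \frac1d\sum_{y \in G_x} f(y)$ has norm $\lambda<1$ on the functions of mean zero in $L^2(\mu)$. Then
  \[
    M(\partial Z) = d\,\langle 1_Z, (I-P)1_Z\rangle \geq d(1-\lambda)\,\mu(Z)(1-\mu(Z)),
  \]
  so $G$ is expanding.

  The shift graph on $[0,1]^{\F_n}$ satisfies $\lambda \leq \sqrt{2n-1}/n < 1$ \cite[\S2]{ln}. Every other Bernoulli shift of $\F_n$ is a factor of this one, and so it satisfies the same bound. Theorem~\ref{thm:expanding} with $k = n+1$ gives $\chi_\mu(\F_n) \leq n+1$.

  Factor of iid colorings of $T_d$ correspond to measurable colorings of its \emph{Bernoulli graphing}. The vertices of this graph are the isomorphism classes of rooted copies of $T_d$ with distinct labels from $[0,1]$, the measure comes from independent uniform labels, and adjacency is given by moving the root to a neighbor. It is acyclic, $d$-regular and measure preserving, and it satisfies $\lambda \leq 2\sqrt{d-1}/d < 1$ \cite[Theorem 2.2]{bsv}. So Theorem~\ref{thm:expanding} applies with $k = \lceil d/2\rceil + 1$.

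  For completeness we recall the lower bounds. Let $c$ be a measurable proper $k$-coloring of the shift graph. For $\mu$-random $x$, put $\xi_0 = c(x)$ and $\xi_i = c(s_i x)$. The edge--vertex entropy inequality for finite-valued factors of Bernoulli shifts of $\F_n$ (see \cite{bowen, bgh}) states that
  \[
    \sum_{i=1}^n H(\xi_0,\xi_i) \geq (2n-1)H(\xi_0).
  \]
  In terms of mutual information this reads $\sum_i I(\xi_0;\xi_i) \leq H(\xi_0)$, and the right side is at most $\log k$. The variables $\xi_0$ and $\xi_i$ have the same law and are almost surely different, whereas two independent samples from this law differ with probability at most $1-1/k$. Hence $I(\xi_0;\xi_i) \geq \log\frac{k}{k-1}$, and so $(\frac{k}{k-1})^n \leq k$. This fails for $n=k=2$ and for $n=k=3$.
\end{proof}

In the proof of Theorem~\ref{thm:expanding}, expansion was used only to derive the decay estimate \eqref{eq:decay}. When the degrees are smaller, the first term on the right of \eqref{eq:count} provides this decay by itself.

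\begin{proof}[Proof of Theorem~\ref{thm:general}]
  We keep the notation above, with $\Delta = 2k-2$. For (b), Claim~\ref{cl:flip} gives a $(2L+1)$-stable Borel partial coloring $c$, and Claim~\ref{cl:paths} with $t=0$ gives $\mu(U(c)) \leq \Delta/L$. Take $L \geq \Delta/\epsilon$, and let $A$ be the set of colored vertices.

  For (a), all degrees are at most $\Delta-1$. By \eqref{eq:count} and \eqref{eq:heads}, every Borel partial coloring satisfies
  \[
    M(D_t) - M(D_{t+1}) \geq \mu(Z_t) \geq M(D_{t+1})/\Delta,
  \]
  and therefore $M(D_t) \leq \Delta(1+1/\Delta)^{-t}$ for all $t$. Starting with every vertex uncolored, use Claim~\ref{cl:flip} to build $3\Delta^t$-stable partial colorings $c_t$ as before. The measures in \eqref{eq:step} are again summable, and $\mu(U(c_t)) \to 0$. Hence $c_t$ converges to a Borel proper $k$-coloring on a conull invariant set.
\end{proof}

\end{document}
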